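\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^{n-1}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\md}{\operatorname{mod}}

\title{Branching of quasiregular mappings\\ requires exponentially large dilatation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there is an absolute constant $H_0>1$ such that, in every
dimension $n\ge3$, a nonconstant quasiregular mapping with linear dilatation
below $H_0$ is a local homeomorphism. Equivalently, the best constant in the
local homeomorphism theorem of Martio--Rickman--V\"ais\"al\"a and Gol'dshtein
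grows exponentially with $n$. More precisely, a branched mapping with inner
dilatation $e^{o(n)}$ has outer dilatation at least $2^{\,n-o(n)}$. The base
$2$ is best possible.
\end{abstract}

\section{Introduction}

Throughout, $D$ is a domain in $\R^n$, $n\ge3$, and $|E|$ is the Lebesgue
measure of $E$. We write $B(x,r)$ for open balls, $B(r)=B(0,r)$,
$\Omega_n=|B(1)|$, and $\omega_{n-1}$ for the area of the unit sphere $\Sph$.

A continuous mapping $f:D\to\R^n$ of class $W^{1,n}_{loc}$ is
{\bf quasiregular} if $\|f'(x)\|^n\le K J(x,f)$ a.e.\ for some $K<\infty$.
Here $J$ is the Jacobian and $\|\cdot\|$ is the operator norm. Let $l(f'(x))$
be the least singular value of $f'(x)$. The {\bf outer}, {\bf inner} and
{\bf linear dilatations} $K_O(f)$, $K_I(f)$, $H(f)$ of a nonconstant
quasiregular mapping are the least constants for which
$$
\|f'\|^n\le K_O\,J,\qquad J\le K_I\,l(f')^n,\qquad \|f'\|\le H\,l(f')
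\qquad\text{a.e.}
$$
The {\bf maximal dilatation} is $K(f)=\max\{K_I(f),K_O(f)\}$. Comparing
singular values gives
\begin{equation}\label{rel}
K_O(f)\le K_I(f)^{n-1},\qquad H(f)^{n/2}\le K(f)\le H(f)^{n-1}.
\end{equation}
The {\bf branch set} $B_f$ consists of the points at which $f$ is not a local
homeomorphism. We call $f$ {\bf branched} if it is nonconstant and
$B_f\ne\emptyset$.

In the plane, $z\mapsto z^2$ is branched and has dilatation $1$. In space
there is a gap. Martio, Rickman and V\"ais\"al\"a \cite{MRV} and Gol'dshtein
\cite{Go} proved in 1971 that
\begin{equation}\label{Kn}
\mathcal K(n):=\inf\{K(f):\ f\text{ is a branched quasiregular mapping in }\R^n\}>1
\end{equation}
for every $n\ge3$. Their proofs use compactness and give no estimate. Winding
mappings show that $\mathcal K(n)\le 2^{n/2}$, see Section 5.

Finding the size of this gap is an old problem. Its best known form is
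Martio's conjecture that $K_I(f)\ge2$ for all branched $f$, see \cite{MRV} and
the account in \cite{Te}. Rajala \cite{Ra} gave a quantitative proof of
(\ref{Kn}), with a bound close to $1$. Kauranen, Luisto and Tengvall
\cite{KLT} found the sharp bounds for mappings of bounded length distortion.
For general quasiregular mappings we know of no earlier result showing even
that $\mathcal K(n)$ is unbounded. This would not follow from the inequality
$K(f)\ge K_I(f)\ge2$ given by Martio's conjecture.

By (\ref{rel}), exponential growth of $\mathcal K(n)$ is the same as a
dimension-free gap for the linear dilatation. Dimension-free distortion
theorems for fixed maximal dilatation go back to \cite{AVV}. V\"ais\"al\"a
\cite[\S13.2]{Va} asked for such theorems under a fixed bound on the linear
dilatation, which allows $K(f)$ to be exponentially large. Two of his
questions, on homeomorphisms, were recently answered in \cite{DF}.

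Here we determine the order of growth of $\log\mathcal K(n)$. We show that
$$
c^{\,n}\le\mathcal K(n)\le2^{n/2}\qquad\text{for all } n\ge3
$$
with an absolute constant $c>1$ (Theorem \ref{thB}). This follows from an
inequality between $K_I$ and $K_O$ (Theorem \ref{thA}) which is asymptotically
sharp (Theorem \ref{thC}).

The proof rests on the fact that the capacity inequality for spherical rings
makes the volume of images of balls grow almost linearly in radius when
$K_I=e^{o(n)}$. Near a suitable branch point this gives a coarse Lipschitz
bound with no dimensional constants. A mapping of the sphere of degree at least
$2$ cannot satisfy such a bound with a constant much below $2$. The last step
is close to the treatment of bounded length distortion in \cite{KLT}, where a
Lipschitz bound is part of the hypothesis.

\section{Preliminaries}

For a mapping $f$ and a ball with $\overline{B(x,r)}\subset D$, let $M_f(x,r)$
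and $m_f(x,r)$ be the maximum and the minimum of $|f(y)-f(x)|$ on the sphere
$|y-x|=r$. The {\bf volume radius} is
$$
s_f(x,r)=\bigl(|f(B(x,r))|/\Omega_n\bigr)^{1/n}.
$$
We omit $x$ when $x=0$. If $f$ is open, then $M_f(x,r)$ is nondecreasing in
$r$ and
\begin{equation}\label{msM}
m_f(x,r)\le s_f(x,r)\le M_f(x,r).
\end{equation}

The next three statements are classical. They can be found in Rickman's book
\cite{Ri}: see Sections I.4, II.4, III.4 and III.5 for the first, II.2 and
II.10 for the second, and III.1, III.2 and VI.8 for the third. The exponent in
Proposition \ref{p1}(iii) is due to Martio \cite{Ma}, and part (iv) is from
\cite{MRV}.

\begin{proposition}\label{p1}
Let $f:D\to\R^n$ be a nonconstant quasiregular mapping.
\begin{itemize}
\item[(i)] $f$ is discrete and open. Its local index $i(x,f)$, the degree of
$(f-f(x))/|f-f(x)|$ on small spheres about $x$, is at least $1$, and is at
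least $2$ on $B_f$. In some neighborhood of $x$ every value is taken at most
$i(x,f)$ times.
\item[(ii)] If $f$ takes every value at most $d$ times on a Borel set $E$, then
$|f(E)|\le\int_EJ(x,f)\,dx\le d\,|f(E)|$.
\item[(iii)] For every $x\in D$, as $r\to0$, the ratio $M_f(x,r)/m_f(x,r)$ is
bounded and $M_f(x,r)=O(r^\mu)$, where $\mu=(i(x,f)/K_I(f))^{1/(n-1)}$.
\item[(iv)] If $B_f\neq\emptyset$, then $\mathcal H^{n-2}(f(B_f))>0$.
\end{itemize}
\end{proposition}

Below, $\capa$ and $\md$ denote the conformal capacity of a condenser and the
conformal modulus of a path family.

\begin{proposition}\label{p2}
Let $f:D\to\R^n$ be a nonconstant quasiregular mapping, and let $A$ be an open
set with compact closure in $D$. Then
$$
\capa(f(A),f(C))\le K_I(f)\,\capa(A,C)
$$
for every compact $C\subset A$. If $f$ takes every value at most $d$ times in
$A$, then $\md\Gamma\le d\,K_O(f)\md f(\Gamma)$ for every path family $\Gamma$
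in $A$.
\end{proposition}

\begin{proposition}\label{p3}
A locally bounded sequence of quasiregular mappings with bounded dilatations
has a locally uniformly convergent subsequence. The limit is quasiregular, and
$K_I$ and $K_O$ are lower semicontinuous under this convergence. An isolated
point is removable for a bounded quasiregular mapping.
\end{proposition}

The following is the volume form of the Schwarz lemma, cf.\ \cite{Ik}.

\begin{proposition}\label{p4}
If $f$ is a nonconstant quasiregular mapping and
$0<\beta\le K_I(f)^{-1/(n-1)}$, then $r^{-\beta}s_f(x,r)$ is nondecreasing in
$r$.
\end{proposition}

\begin{proof}
By symmetrization, see \cite[Section 2.2.3]{Maz}, every bounded condenser
satisfies
$$
\capa(A,C)\ge\omega_{n-1}\Bigl(\frac1n\log\frac{|A|}{|C|}\Bigr)^{1-n}.
$$
Apply this to the image of $(B(x,r'),\overline{B(x,r)})$, $r<r'$, and use
Proposition \ref{p2}. We obtain
$$
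\Bigl(\log\frac{s_f(x,r')}{s_f(x,r)}\Bigr)^{1-n}
\le K_I(f)\Bigl(\log\frac{r'}{r}\Bigr)^{1-n},
$$
which gives the assertion.
\end{proof}

It is known that a self-mapping of the sphere with Lipschitz constant less than
$2$ has degree $0$ or $\pm1$, see \cite{Ol} and \cite[Chapter 2]{Gr}. We need a
version with an additive error and include the proof.

\begin{proposition}\label{p5}
Let $0<\delta\le10^{-4}$, and let $\varphi:\Sph\to\Sph$ be continuous with
$\deg\varphi\ge2$ and
$$
|\varphi(x)-\varphi(x')|\le L\,(|x-x'|+3\delta)\qquad\forall\ x,x'\in\Sph.
$$
Then $L\ge2/(1+5\sqrt\delta)$.
\end{proposition}

\begin{proof}
Suppose that $L(1+5\sqrt\delta)<2$, and let $\langle x,x'\rangle\ge0$. Divide
the arc from $x$ to $x'$ into $N=\lceil\delta^{-1/2}\rceil$ equal parts. The
images of consecutive division points are at Euclidean distance at most
$t=L(\pi/(2N)+3\delta)\le4\sqrt\delta$. Their spherical distance is therefore
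at most $t(1+t^2)$. So the spherical distance from $\varphi(x)$ to
$\varphi(x')$ is at most
$$
L\Bigl(\frac\pi2+3\delta N\Bigr)(1+16\delta)
\le\frac\pi2\,L\,(1+5\sqrt\delta)<\pi.
$$
Thus $\varphi(x)=-\varphi(x')$ implies $\langle x,x'\rangle<0$.

For $a\in\Sph$ put $V_a=\Sph\setminus\varphi(\{x:\langle x,a\rangle\ge0\})$.
This set is open and contains $-\varphi(a)$. Since $\varphi$ is surjective, the
sets $V_a$ cover $\Sph$. Take a partition of unity $\chi_k$ subordinate to a
finite subcover $V_{a_k}$, and set $b(y)=-\sum_k\chi_k(y)\,a_k$. Then
$\langle x,b(\varphi(x))\rangle>0$ for all $x$. Hence $b$ has no zeros, and
$\psi=b/|b|$ has the property that $\psi\circ\varphi$ is homotopic to the
identity. So $\deg\psi\cdot\deg\varphi=1$, a contradiction.
\end{proof}

\section{The main lemma and its consequences}

Let $\mathfrak P_d$ be the class of quasiregular mappings $h:\R^n\to\R^n$ such
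that $h^{-1}(0)=\{0\}$, $h(x)\to\infty$ as $x\to\infty$, and
$$
\varphi_h=\frac{h}{|h|}:\ \Sph\to\Sph
$$
has degree $d$. The degree of such an $h$ over any point equals $d$, and all
local indices are positive. Hence $h$ takes every value at most $d$ times.

Let $\iota(x)=x/|x|^2$. For $h\in\mathfrak P_d$ put
$h^*=\iota\circ h\circ\iota$ and $h^*(0)=0$. The origin is removable by
Proposition \ref{p3}, so $h^*\in\mathfrak P_d$. The mappings $h$ and $h^*$ have
the same dilatations.

In this section $\delta$ is a parameter, and we assume that
\begin{equation}\label{par}
\frac1n\le\delta\le10^{-4},\qquad
\kappa:=36\,\delta\log\frac1\delta\le10^{-3}.
\end{equation}
We put $R=1/\delta$ and $\beta=1-2\delta$. Note that $\delta\le\kappa/300$.
Note also that Proposition \ref{p4} applies with this $\beta$ whenever
$K_I\le e^{\delta n}$.

\begin{lemma}\label{main}
Let $h\in\mathfrak P_d$ satisfy
\begin{equation}\label{hyp1}
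K_I(h)\le e^{\delta n},\qquad d\le e^{3\delta n},
\end{equation}
\begin{equation}\label{hyp2}
s_h(R)\le R^{1+24\delta}s_h(1),\qquad s_{h^*}(R)\le R^{1+24\delta}s_{h^*}(1).
\end{equation}
Suppose also that $\lambda:=(d\,K_O(h))^{1/n}\le2$. Then
\begin{equation}\label{concl}
|\varphi_h(x)-\varphi_h(x')|\le\frac{\lambda}{1-20\sqrt\kappa}\,
\bigl(|x-x'|+3\delta\bigr)\qquad\forall\ x,x'\in\Sph.
\end{equation}
\end{lemma}

\begin{remark}
By Proposition \ref{p4} we always have $s_h(R)\ge R^{1-2\delta}s_h(1)$. So
(\ref{hyp2}) says that the volume radii of $h$ and $h^*$ grow almost as slowly
as possible between the scales $1$ and $R$.
\end{remark}

\begin{proof}[Proof of Lemma \ref{main}]
Write $S=s_h(1)$ and $S^*=s_{h^*}(1)$. The hypotheses are symmetric in $h$ and
$h^*$, so Steps 1 and 2 apply to both mappings. Note that
$\lambda e^\kappa\le3$.

\medskip
{\it Step 1. A coarse Lipschitz estimate.} Let $|z|\le2$. Then
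$B(z,R-2)\subset B(R)$. By Proposition \ref{p4} and (\ref{hyp2}),
$$
s_h(z,\delta)\le\Bigl(\frac{\delta}{R-2}\Bigr)^{\beta}R^{1+24\delta}S
\le\frac{\delta\,R^{28\delta}}{1-2\delta}\,S\le\delta e^\kappa S.
$$
Applying Proposition \ref{p4} once more, we get
\begin{equation}\label{vol}
s_h(z,t)\le e^\kappa S\,\delta\,(t/\delta)^\beta,
\qquad |z|\le2,\quad 0<t\le\delta.
\end{equation}
By Jensen's inequality and Proposition \ref{p1}(ii),
\begin{equation}\label{mean}
\frac1{|B(z,t)|}\int_{B(z,t)}\|h'\|\,dx
\le\lambda\,\frac{s_h(z,t)}{t}\le\lambda e^\kappa S\,(t/\delta)^{\beta-1}.
\end{equation}

We now follow Morrey's averaging argument. Let $h_t(z)$ be the mean value of
$h$ over $B(z,t)$. Both $|\partial_th_t(z)|$ and the norm of the
$z$-derivative of $h_t$ are bounded by the left side of (\ref{mean}). Hence
$h_\delta$ is $\lambda e^\kappa S$-Lipschitz on $\overline{B(2)}$. Integration
in $t$ gives $|h_\delta-h|\le\lambda e^\kappa S\delta/\beta$ there. Since
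$2/\beta\le3$,
\begin{equation}\label{lip}
|h(x)-h(x')|\le\lambda e^\kappa S\,\bigl(|x-x'|+3\delta\bigr)
\qquad\forall\ x,x'\in\overline{B(2)}.
\end{equation}

\medskip
{\it Step 2. The set where $|h|$ is close to $S$ is not too small.} We claim
that there is an open set $X$ such that
\begin{equation}\label{X}
X\subset\{e^{-2\kappa}<|x|<1+\delta\},\qquad
|X|\ge\Omega_ne^{-2\kappa n},\qquad |h|\ge(1-\kappa)S\ \text{ on }X.
\end{equation}
Let $E=\{x\in B(1):|h(x)|\ge e^{-\delta}S\}$. Then
$h(E)=h(B(1))\setminus B(e^{-\delta}S)$. Since $\delta n\ge1$,
$$
\int_EJ(x,h)\,dx\ge|h(E)|\ge\Omega_nS^n(1-e^{-\delta n})\ge\tfrac12\Omega_nS^n.
$$
Let $E'\subset B(1+\delta)$ be the open $\delta$-neighborhood of $E$. By
Fubini's theorem, Proposition \ref{p1}(ii) and (\ref{vol}),
$$
\Omega_n\delta^n\int_EJ(x,h)\,dx
\le\int_{E'}\int_{B(z,\delta)}J(x,h)\,dx\,dz
\le|E'|\,d\,\Omega_n(e^\kappa S\delta)^n.
$$
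By (\ref{hyp1}) it follows that
$$
|E'|\ge\frac{\Omega_ne^{-\kappa n}}{2d}\ge\Omega_ne^{-(\kappa+4\delta)n}
\ge2\,\Omega_ne^{-2\kappa n}.
$$
So $X=E'\setminus\overline{B(e^{-2\kappa})}$ has the first two properties in
(\ref{X}). By (\ref{lip}), on $E'$ we have
$|h|\ge e^{-\delta}S-12\delta S\ge(1-\kappa)S$. This proves the claim.

\medskip
{\it Step 3. Comparison of $S$ and $S^*$.} Let $X^*$ be the set given by Step 2
for $h^*$, and let $\Delta=\operatorname{dist}(X,X^*)$. By the parallelogram
law, every point of $\frac12(X+X^*)$ has squared norm at most
$(1+\delta)^2-\Delta^2/4$. By the Brunn--Minkowski inequality, this set has
measure at least $\Omega_ne^{-2\kappa n}$. Therefore
$$
e^{-4\kappa}\le(1+\delta)^2-\Delta^2/4,
\qquad\text{and so}\qquad\Delta^2\le17\kappa.
$$
Choose $x\in X$ and $x'\in X^*$ with $|x-x'|<5\sqrt\kappa$, and put
$x''=\iota(x')$. Then $|x''|\le2$ and
$|x''-x'|\le2\sinh2\kappa\le\sqrt\kappa$. Moreover,
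$$
|h(x'')|=\frac1{|h^*(x')|}\le\frac1{(1-\kappa)S^*}.
$$
Now (\ref{lip}) and (\ref{X}) give
$$
(1-\kappa)S\le|h(x)|\le\frac1{(1-\kappa)S^*}+3S\,(6\sqrt\kappa+3\delta).
$$
Since $9\delta\le\kappa$ and $3\kappa\le\sqrt\kappa$, we conclude that
\begin{equation}\label{SS}
S\,S^*\le\frac1{1-19\sqrt\kappa}.
\end{equation}

\medskip
{\it Step 4. Passage to the sphere.} For nonzero $y,y'\in\R^n$,
$$
\Bigl|\frac y{|y|}-\frac{y'}{|y'|}\Bigr|^2
=\frac{|y-y'|^2-(|y|-|y'|)^2}{|y|\,|y'|}
\le\frac{|y-y'|^2}{|y|\,|y'|}=|y-y'|\,|\iota(y)-\iota(y')|.
$$
On $\Sph$ we have $h^*=\iota\circ h$. So for $x,x'\in\Sph$, the estimate
(\ref{lip}) for $h$ and for $h^*$ yields
\begin{align*}
|\varphi_h(x)-\varphi_h(x')|^2&\le|h(x)-h(x')|\,|h^*(x)-h^*(x')|\\
&\le\lambda^2e^{2\kappa}S\,S^*\bigl(|x-x'|+3\delta\bigr)^2.
\end{align*}
Finally, (\ref{SS}) and the inequality
$e^{-\kappa}(1-19\sqrt\kappa)^{1/2}\ge1-20\sqrt\kappa$ give (\ref{concl}).
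\end{proof}

\begin{corollary}\label{cor3}
If $h\in\mathfrak P_d$ with $d\ge2$ satisfies (\ref{hyp1}) and (\ref{hyp2}),
then $K_O(h)^{1/n}\ge2-42\sqrt\kappa$.
\end{corollary}

Indeed, $\lambda\ge2(1-5\sqrt\delta)(1-20\sqrt\kappa)$. This is trivial if
$\lambda>2$, and otherwise it follows from Lemma \ref{main} and Proposition
\ref{p5}. It remains to note that $K_O(h)^{1/n}\ge\lambda(1-3\delta)$ by
(\ref{hyp1}), and that $5\sqrt\delta+3\delta\le\sqrt\kappa$.

\section{Conditions that exclude branching}

\begin{theorem}\label{thA}
Let $f:D\to\R^n$, $n\ge3$, be a branched quasiregular mapping, and put
$$
\delta=\frac{1+\log K_I(f)}{n}.
$$
If $\delta\le1/2$, then
\begin{equation}\label{eqA}
K_O(f)^{1/n}\ \ge\ 2-252\sqrt{\delta\log(1/\delta)}.
\end{equation}
\end{theorem}

\begin{remark}
The right side of (\ref{eqA}) equals $2-42\sqrt\kappa$, where
$\kappa=36\,\delta\log(1/\delta)$. If $\kappa>10^{-3}$, it is less than $1$ and
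there is nothing to prove. If $\kappa\le10^{-3}$ and $\delta\le1/2$, then
$\delta<10^{-4}$. So we may assume (\ref{par}), and in particular $n\ge10^4$.
We have not tried to optimize the numerical constants.
\end{remark}

By Corollary \ref{cor3}, Theorem \ref{thA} reduces to the next statement. Its
proof uses rescaling limits at a point, as in \cite{GMRV}. The point and the
scale have to be chosen with care.

\begin{lemma}\label{blow}
Let $f$ and $\delta$ be as in Theorem \ref{thA}, and assume (\ref{par}). Then
there are $d\ge2$ and $h\in\mathfrak P_d$ satisfying (\ref{hyp1}),
(\ref{hyp2}) and $K_O(h)\le K_O(f)$.
\end{lemma}

\begin{proof}
{\it Step 1. Choice of the point.} Put $\alpha=1+3/n$, so that
$\alpha(n-2)>n$. We claim that there is $x_0\in B_f$ such that
\begin{equation}\label{slow}
M_f(x_0,r)>r^\alpha\qquad\text{for arbitrarily small }r.
\end{equation}
Otherwise $B_f$ is a countable union of bounded sets $E_k$ such that
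$M_f(x,r)\le r^\alpha$ for all $x\in E_k$ and $r\le1/k$. As $r\to0$, the set
$E_k$ can be covered by $O(r^{-n})$ balls of radius $r$ centered in $E_k$.
Their images have diameter at most $2r^\alpha$. Since
$r^{\alpha(n-2)-n}\to0$, we get $\mathcal H^{n-2}(f(E_k))=0$ for all $k$. This
contradicts Proposition \ref{p1}(iv).

We may assume that $x_0=0=f(0)$. Let $d=i(0,f)\ge2$. By (\ref{slow}) and
Proposition \ref{p1}(iii), $(d/K_I(f))^{1/(n-1)}\le\alpha$. Hence
\begin{equation}\label{dbound}
d\le e^3K_I(f)\le e^{3\delta n}.
\end{equation}

\medskip
{\it Step 2. Bounds near the point.} By Proposition \ref{p1} there are $r_0>0$
and $Q\ge1$ with the following properties. The mapping $f$ takes every value at
most $d$ times in a neighborhood of $\overline{B(r_0)}$, and
\begin{equation}\label{Q}
0<M_f(r)\le Q\,m_f(r),\qquad0<r\le r_0.
\end{equation}
The constant $Q$ may depend on $f$ and $n$. Its effect will be removed in
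Step 4.

Let $\gamma=(d\,K_O(f))^{1/(n-1)}$. For $0<r<r'\le r_0$ we have
\begin{equation}\label{two}
Q^{-1}(r'/r)^\beta\le\frac{M_f(r')}{M_f(r)}\le Q\,(r'/r)^\gamma.
\end{equation}
The left inequality follows from Proposition \ref{p4}, (\ref{msM}) and
(\ref{Q}). For the right one, apply the second part of Proposition \ref{p2} to
the paths joining the boundary spheres of the ring $r<|x|<r'$. If
$m_f(r')>M_f(r)$, this gives
$$
\Bigl(\log\frac{r'}r\Bigr)^{1-n}\le d\,K_O(f)
\Bigl(\log\frac{m_f(r')}{M_f(r)}\Bigr)^{1-n}.
$$
So in all cases $m_f(r')\le(r'/r)^\gamma M_f(r)$, and (\ref{Q}) completes the
proof of (\ref{two}).

\medskip
{\it Step 3. The limit mapping.} Fix a positive integer $N$ so large that
$T=2N\log R$ satisfies $2\log Q\le\delta T$. There is a sequence $r_j\to0$ with
\begin{equation}\label{win}
M_f(e^Tr_j)\le e^{(1+4\delta)T}M_f(r_j).
\end{equation}
Indeed, if the opposite inequality held for all small $r$, iteration would give
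$M_f(r)=O(r^{1+4\delta})$. This contradicts (\ref{slow}), because
$1+4\delta>\alpha$.

Put $g_j(x)=f(r_jx)/M_f(r_j)$. By (\ref{Q}) and (\ref{two}),
$$
Q^{-2}\min\{|x|^\beta,|x|^\gamma\}\le|g_j(x)|\le Q\max\{|x|^\beta,|x|^\gamma\}
\qquad\text{for }|x|\le r_0/r_j.
$$
By Proposition \ref{p3}, a subsequence converges locally uniformly to a
quasiregular mapping $g:\R^n\to\R^n$ with $K_I(g)\le K_I(f)$ and
$K_O(g)\le K_O(f)$. The limit satisfies the same two-sided bound. The mappings
$g_j/|g_j|$ have degree $d$ on $\Sph$ for large $j$ and converge uniformly
there. Hence $g\in\mathfrak P_d$. By (\ref{Q}) and (\ref{win}),
\begin{equation}\label{gwin}
M_g(e^T)\le Q\,e^{(1+4\delta)T}m_g(1).
\end{equation}

\medskip
{\it Step 4. Choice of the scale.} For $\tau\in\R$ set
$$
u(\tau)=\log s_g(e^\tau)-\beta\tau,\qquad
v(\tau)=-\log s_{g^*}(e^{-\tau})-\beta\tau.
$$
Both functions are nondecreasing by Proposition \ref{p4}. By (\ref{msM}) for
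$g$ and $g^*$, the numbers $s_g(t)$ and $1/s_{g^*}(1/t)$ both lie between
$m_g(t)$ and $M_g(t)$. So by (\ref{gwin}) the increment of $u+v$ on $[0,T]$ is
at most
$$
2(1+4\delta-\beta)T+2\log Q\le13\,\delta T.
$$
Divide $[0,T]$ into $N$ intervals of length $2\log R$. On one of them the
increment of $u+v$ is at most $26\,\delta\log R$. Let $\tau_0$ be its midpoint.
By monotonicity,
$$
u(\tau_0+\log R)-u(\tau_0)\le26\,\delta\log R,\qquad
v(\tau_0)-v(\tau_0-\log R)\le26\,\delta\log R.
$$
Put $h(x)=g(e^{\tau_0}x)$. Then $h^*(x)=g^*(e^{-\tau_0}x)$. Since
$\beta+26\delta=1+24\delta$, the last two inequalities are exactly
(\ref{hyp2}). The conditions (\ref{hyp1}) follow from
$K_I(h)\le K_I(f)\le e^{\delta n}$ and (\ref{dbound}).
\end{proof}

\begin{corollary}\label{cor4}
If $n\ge10^7$, then every branched quasiregular mapping in $\R^n$ satisfies
$$
K_I(f)>\exp(10^{-7}n)\qquad\text{or}\qquad K_O(f)\ge(3/2)^n.
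$$
\end{corollary}

Indeed, if the first inequality fails, then $\delta\le2\cdot10^{-7}$, and the
right side of (\ref{eqA}) exceeds $3/2$.

\begin{theorem}\label{thB}
There is an absolute constant $c>1$ such that $\mathcal K(n)\ge c^{\,n}$ for
all $n\ge3$. Consequently, there is an absolute constant $H_0>1$ such that, for
all $n\ge3$, every nonconstant quasiregular mapping $f:D\to\R^n$ with
$H(f)<H_0$ is a local homeomorphism.
\end{theorem}

\begin{proof}
By Corollary \ref{cor4}, $\mathcal K(n)^{1/n}\ge\exp(10^{-7})$ for
$n\ge10^7$. In each of the finitely many remaining dimensions,
$\mathcal K(n)^{1/n}>1$ by (\ref{Kn}). Hence
$c:=\inf_{n\ge3}\mathcal K(n)^{1/n}>1$. If $f$ is branched, then (\ref{rel})
gives $H(f)\ge K(f)^{1/(n-1)}\ge c$. So we may take $H_0=c$.
\end{proof}

By Zorich's theorem \cite{Zo}, a locally homeomorphic quasiregular mapping
$\R^n\to\R^n$, $n\ge3$, is a homeomorphism onto $\R^n$. This gives a global
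statement.

\begin{corollary}
For all $n\ge3$, every nonconstant quasiregular mapping $f:\R^n\to\R^n$ with
$H(f)<H_0$, or with $K(f)<c^{\,n}$, is a homeomorphism of $\R^n$ onto itself.
\end{corollary}

\section{Sharpness of the conditions}

Write points of $\R^n=\R^2\times\R^{n-2}$ in cylindrical coordinates
$(r,\theta,z)$. For $1/2\le a\le1$ consider the winding mapping
$$
w_a(r,\theta,z)=(ar,\,2\theta,\,z).
$$
It is Lipschitz and is branched along $\{r=0\}$. Off this set the singular
values of $w_a'$ are $a,\,2a,\,1,\dots,1$. Therefore
\begin{equation}\label{wind}
K_I(w_a)=2a^{2-n},\qquad K_O(w_a)=2^{n-1}a^{n-2},\qquad H(w_a)=2.
\end{equation}
For $a=2^{-1/2}$ the inner and outer dilatations both equal $2^{n/2}$. Thus
$\mathcal K(n)\le2^{n/2}$, and the exponential order in Theorem \ref{thB} is
the correct one. The next statement shows that the number $2$ in Theorem
\ref{thA} cannot be increased.

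\begin{theorem}\label{thC}
Let $K_n\ge2$ and $\log K_n=o(n)$. Let $\mathcal O_n$ be the infimum of
$K_O(f)$ over all branched quasiregular mappings in $\R^n$ with
$K_I(f)\le K_n$. Then
$$
\lim_{n\to\infty}\mathcal O_n^{1/n}=2.
$$
\end{theorem}

\begin{proof}
By (\ref{wind}) with $a=1$, we have $\mathcal O_n\le2^{n-1}$. For the mappings
in question $\delta\le(1+\log K_n)/n\to0$. So Theorem \ref{thA} gives
$\liminf\mathcal O_n^{1/n}\ge2$.
\end{proof}

\begin{remark}
If $f$ is branched and $K_I(f)\le2$, then (\ref{eqA}) gives
$$
K_O(f)^{1/n}\ge2-C\sqrt{(\log n)/n}
$$
with an absolute constant $C$. By (\ref{rel}) the same lower bound then holds
for $K_I(f)$, in agreement with Martio's conjecture.
\end{remark}

\begin{remark}
We have not found the exact exponential rate of $\mathcal K(n)$. All the
mappings $w_a$ satisfy $K_IK_O=2^n$, and one may ask whether
$K_I(f)K_O(f)\ge2^n$ for every branched $f$. This would give
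$\mathcal K(n)=2^{n/2}$ and, by (\ref{rel}), Martio's conjecture. Theorem
\ref{thA} proves this inequality only up to a factor $e^{o(n)}$, and only in
the range $K_I(f)=e^{o(n)}$.
\end{remark}

\end{document}
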